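# Essential tangles and L-space surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic knot in $S^3$ which is the union of two essential tangles, with any number of strings, has no nontrivial L-space surgery. This is the hyperbolic case of a conjecture of Lidman–Moore and Baker–Moore. In particular, a hyperbolic knot with a finite surgery has no essential meridional planar surface. The proof uses the tangles to order the cosets of the peripheral subgroup, and then turns the resulting left order on a toroidal manifold into a taut foliation.

## 1. Introduction

A tangle inside a knot $K$ often controls all the surgered manifolds $K(r)$. In [Wu], Wu constructed branched surfaces that stay laminar after every nontrivial surgery, for most Montesinos knots and for all nontrivial extensions of many Montesinos tangles. Such constructions depend on the shape of the tangles. One would like to know what follows from essentiality alone. A sphere meeting $K$ in $2n$ points gives an *essential tangle decomposition* if it meets the knot exterior in an incompressible, boundary incompressible surface.

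The natural setting for the question is that of L-spaces. These include all manifolds with finite fundamental group [OS2], and they have no co-oriented taut foliation [OS1, Bo, KR]. Lidman and Moore [LM], and Baker and Moore [BM], conjectured that a knot with a nontrivial L-space surgery has no essential tangle decomposition. The case $n=1$ is due to Krcatovich [Kr], and the case $n=2$ to Lidman, Moore and Zibrowius [LMZ]. Both proofs use knot Floer homology. We treat all $n$.

**Theorem 7.2** *A hyperbolic knot in $S^3$ with an essential tangle decomposition has no nontrivial L-space surgery.*

**Corollary 7.3** *Let $K$ be a hyperbolic knot with a nontrivial surgery that has finite fundamental group, or is any other L-space. Then its exterior contains no essential meridional planar surface, and every thin position of $K$ is a bridge position.*

For lens space surgeries this is predicted by the Berge conjecture. We do not treat satellite knots, and we do not produce a persistently laminar branched surface. What persists is an order. A subgroup $L$ of $G$ is *relatively convex* if $G/L$ has a $G$-invariant linear order.

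**Theorem 3.4** *If a hyperbolic knot has an essential tangle decomposition, then its peripheral subgroup is relatively convex in the knot group.*

So any manifold made from two copies of the exterior has left-orderable fundamental group. If $K$ had an L-space surgery, one of these manifolds would be an L-space. The following result excludes this.

**Theorem 7.1** *Let $Y$ be a rational homology sphere obtained by gluing two hyperbolic knot exteriors. If $\pi_1Y$ is left-orderable, then $Y$ has a co-oriented taut foliation.*

This implication is part of the L-space conjecture [BGW]. It was proved for graph manifolds by Boyer and Clay [BC], and for Heegaard genus two by Li [Li]. Baik, Hensel and Wu [BHW] obtained a foliation outside a ball.

Several of our methods have earlier models. For torus boundary, the circle actions of Section 3 come from universal circles [CD, BGH]. Our hierarchies are modeled on Lackenby's [La], and they terminate by an argument of Ghiggini, Ni [Ni] and Juhász [Ju2]. Lemma 2.2 is in the spirit of Bludov and Glass [BG], and Lemma 2.3 varies a construction of Dicks and Šunić [DS]. Ordered families of minimizers and their gaps come from the theory of Moser and Bangert [Ba].

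Section 2 contains three lemmas on orders, and Section 3 proves Theorem 3.4. Section 4 introduces surfaces minimizing a combination of area and Euler characteristic. Section 5 studies the gaps between such surfaces, and Section 6 shows how to remove a gap that is out of balance. Section 7 proves the remaining results.

All manifolds are orientable. We use sutured manifolds as in [Ga].

## 2. Orders and trees

Let $\Gamma$ be a hyperbolic knot group, with peripheral subgroup $\Pi$. A subgroup $L$ of $H$ is *root-closed* if it contains every element of $H$ that has a nonzero power in $L$. A *cut* of a circularly ordered set is a linear order inducing the circular order.

**Lemma 2.1** *Let $H$ have infinite index in $\Gamma$. Let $L\le H$ be trivial, root-closed and cyclic, or equal to $\Pi$. Then $L$ is relatively convex in $H$.*

**Proof.** By the relative Burns–Hale theorem [ADS], it suffices to check the following: every subgroup $H'\ne L$ generated by $L$ and finitely many other elements has a map onto $\mathbb Z$ killing $L$. This is clear if $H'$ is abelian. Otherwise a compact core of the cover corresponding to $H'$ has a boundary component of genus at least two, so $b_1(H')\ge2$. If $L=\Pi$ it also has a boundary torus, so $b_1(H')\ge3$. $\Box$

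**Lemma 2.2** *Let an infinite index subgroup $G$ of $\Gamma$ act without inversions on a countable tree. Suppose given, equivariantly, countable circularly ordered sets $\Omega_v,\Omega_e$ for the vertices and edges, and order-preserving inclusions $\Omega_e\subset\Omega_v$. Assume that $|\Omega_e|\ge2$ and that every cut of $\Omega_e$ has cyclic stabilizer in $G_e$. Then the $\Omega_v$ embed equivariantly in one circularly ordered $G$-set, and the embeddings agree on the $\Omega_e$. A point of the colimit with root-closed stabilizer is identified with no other point.*

**Proof.** For each edge $e=uv$ we keep an equivariant order-preserving identification of a subset $D_e\supset\Omega_e$ of $\Omega_u$ with a subset of $\Omega_v$. We show how to extend it to a point $x\in\Omega_u-D_e$.

The point $x$ determines a cut $\xi$ of $D_e$. The stabilizer $C$ of $\xi$ in $G_e$ is cyclic, and it either fixes $x$ or moves it freely. Let $\eta$ be the cut of $\Omega_v$ at the beginning of the interval of points lying in $\xi$. Its stabilizer $G_\eta\le G_v$ contains $C$. Let $L$ be the root closure in $G_\eta$ of the stabilizer of $x$ in $C$. Order $G_\eta/L$ by Lemma 2.1, reversing the order if necessary so that $C$ moves the base point in the same direction as it moves $x$. Insert copies of this ordered set in $\Omega_v$ along the orbit of $\eta$, and identify the $G_e$-orbit of $x$ with that of the base point. After countably many steps every identification is a bijection.

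Now suppose that $x$ represents a point with root-closed stabilizer $G_x$. The vertices at which this point occurs form a subtree, which contains $u$ but not $v$. An element of $L$ lies in $G_x$ and fixes $v$, so it fixes $e$. Hence the step does not enlarge $G_x$. $\Box$

**Lemma 2.3** *Let $G=A_1*_QA_2$, where $Q$ is a proper relatively convex subgroup of both factors.*

*(1) $Q$ is relatively convex in $G$.*

*(2) Suppose $\lambda$ translates a line in the Bass–Serre tree and $\mu$ fixes that line pointwise. Then $\langle\mu,\lambda\rangle$ lies in a proper relatively convex subgroup of $G$.*

**Proof.** The edges at each vertex are invariantly ordered. Call the even integers *centers* for vertices of the first type, and the odd integers centers for the others. Fix a function $\tau:\mathbb Z\to\{\pm1\}$.

We order the pairs $(e,x)$, where $e$ is an edge and the *position* $x$ lies in $\mathbb Z+\frac12$. To transport a position across a vertex from $e'$ to $e$, replace it by the nearest center $k$. Then replace $k$ by $k+\tau(k)$ if $e'>e$, and by $k-\tau(k)$ otherwise. Compare two pairs by transporting them to any edge of the path joining them. The two positions there are distinct, by parity.

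The result does not depend on the edge. Indeed, suppose the pairs arrive at a vertex through different edges, with centers $k$ and $k'$. On either side of the vertex the comparison is that of $k$ with $k'$ if these differ. If $k=k'$, it is the order of the two edges, reversed when $\tau(k)=-1$. Any three pairs can be compared at a single edge, or at a single vertex by this lexicographic rule. So we have a $G$-invariant linear order, which proves (1).

For (2), let $p=(e,\frac12)$ with $e$ on the line. Transporting $\lambda^mp$ to $e$, for $m>0$, gives a walk $k\mapsto k+\tau(k)\epsilon_j$ with periodic signs $\epsilon_j$. Let $s$ be their sum over one period. Take $\tau=1$ if $s=0$, and otherwise let $\tau(k)$ have the sign of $-sk$ for $k\neq0$. The walk then stays bounded.

Reversing the order if necessary, assume $\lambda p>p$. The set of pairs lying below some $\lambda^mp$ is an initial segment invariant under $\mu$ and $\lambda$. It is not $G$-invariant: no vertex has a first or last edge, so translates of $p$ have positions at $e$ that are unbounded in both directions. Its stabilizer is the required subgroup. $\Box$

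## 3. Circular orders in tangle exteriors

Let $P$ be the planar surface of an essential tangle decomposition of a hyperbolic knot, and let $X$ be one of the two tangle exteriors. The double of $X$ along $P$ is an irreducible link exterior in $S^3$. In particular, closed surfaces in its submanifolds are separating.

We consider connected $\pi_1$-injective submanifolds $N\subset X$ for which $C=N\cap P$ is incompressible. Let $M$ be the double of $N$ along $C$, or $N$ itself if $C$ is empty. We suppose that $M$ has sutures $\sigma$ and surfaces $R_\pm$ invariant under the reflection. We call $N$ *taut* if

* $M$ is irreducible and $R=R_+\cup R_-$ has no closed component;
* both $R_+$ and $R_-$ maximize $\chi$ among all oriented surfaces with boundary $\sigma$ and without sphere components.

Then $M$ is taut and strongly balanced in the usual sense.

An invariant oriented curve system $c\subset\partial M$ is *coherent* if it crosses each suture in one direction only, has no trivial arc in $R$, and has the following property. Each of its closed curves in $R$ can be joined to $\partial R$, on either side, by an arc crossing $c$ in one direction only. Every invariant class has a coherent representative: minimize the crossings with $\sigma$, and then the number of curves.

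Suppose $c$ bounds. A surface $S$ without closed components, bounded by the oriented sum $c+k\sigma$, is *optimal* if it minimizes $-\chi(S)+k\chi(R_+)$ over all such surfaces and all $k\ge0$.

**Lemma 3.1** *There is an invariant optimal surface. Decomposing along it, or along an invariant family of incompressible product annuli, gives taut pieces.*

**Proof.** Consider a surface with boundary $k\sigma$. Since closed surfaces separate, its complementary regions can be numbered mod $k$. This divides it into $k$ surfaces, each with boundary $\sigma$. So if it has no spheres, its Euler characteristic is at most $k\chi(R_+)$. Taking the double curve sum of $S$ with a fixed surface bounded by $-c$, after removing trivial intersections, we see that the minimum exists.

Cut an optimal surface along $C$, after removing trivial circles, and double each half. The average of the two Euler characteristics is $\chi(S)$, so both doubles are optimal.

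A surface bounded by the new sutures has boundary $c+(k+1)\sigma$ in $M$. So tautness follows from optimality, as in [Sc]. In the case of product annuli, competing surfaces glue to a competitor in $M$. $\Box$

The *cusps* of $N$ are the components of $C$, together with any finite set of small *dummy* disks straddling the sutures, at least two on each suture. They cut the sutures into arcs, called *edges*.

Let $F$ be a component of the preimage of $R$, or of a decomposing surface, in the universal cover $\widetilde N$. It meets each lifted cusp in a connected set. For a component of $C$ this holds because the doubled surface is $\pi_1$-injective in $M$. For a dummy cusp it will hold because $F$ separates and all sheets cross the cusp in the same direction. So the cusps meeting $F$ are circularly ordered around its boundary. The stabilizer of a cut of this order is cyclic.

A circular order on the cusps of $\widetilde N$ is *compatible* if it is $\pi_1N$-invariant and restricts to this order on each lift of a component of $R$.

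Cusp stabilizers are root-closed. Otherwise, by [JS], some solid torus in $N$ meets $C$ in an annulus winding at least twice around it. The core of the annulus bounds a disk on the other side of the decomposing sphere, and this gives a punctured lens space in $S^3$.

**Lemma 3.2** *Suppose the pieces of a decomposition in Lemma 3.1 have compatible orders for every choice of dummy cusps. Then so does $N$.*

**Proof.** Consider first an optimal surface $S$. Put a dummy cusp wherever $\partial S$ enters or leaves a suture annulus, so that inside these annuli it runs along edges. Drag each closed curve of $\partial S\cap R$ in $N$ to a new dummy cusp, along a coherent arc on the side where $S$ joins $R$ smoothly. This only adds dummy cusps to the pieces.

Now $S$ meets $R$ in arcs joining cusps. Apply Lemma 2.2 to the tree dual to $S$, with $\Omega_e$ the set of cusps on a lift of $S$. We obtain an invariant circular order on the cusps of $\widetilde N$. Each lift of $R$ is a tree of ideal polygons glued along sides, and each polygon is correctly ordered. Hence so is their union.

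A product annulus meeting $C$ in vertical arcs is the double of a bigon with two cusps, and the same argument applies. For an annulus disjoint from $C$, the dummy cusps along a lift of either new suture form a bi-infinite monotone sequence. Equivariantly add a point at each of its two ends, and use these two points as $\Omega_e$. The cusps of the adjacent lifts of $R$ lie in opposite arcs between these points, so again the order is compatible. $\Box$

We shall induct on the rank of sutured Floer homology, using the following results of Juhász [Ju1, Ju2].

* A taut balanced manifold has rank at least one, with equality only for products. Rank is multiplicative over components, and does not increase under decomposition along incompressible product annuli.
* Decomposition along a nice surface $S$ picks out the summand of Spin$^c$ structures with $\langle c_1,[S]\rangle=\chi(S)+I(S)-r(S)$. Here $I(S)$ is minus half the number of crossings with the sutures, and $r(S)$ is a rotation number of $\partial S$.

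Coherence allows our surfaces to be made nice by the finger moves in the proof of [Ju1, Lemma 4.5], which do not change the decomposition.

**Proposition 3.3** *Every taut $N$ has a compatible order.*

**Proof.** This is clear if $M$ is a product.

Suppose next that $N$ is a ball. Then $R_+\cap N$ and $R_-\cap N$ consist of the same number $f$ of disks, which we call faces. Let $\mathcal A$ be a nonempty proper set of positive faces, and let $\mathcal B$ be the set of negative faces sharing an edge with one of them. Take the faces in $\mathcal A$, the negative faces not in $\mathcal B$, and disks spanning those boundary curves of $\mathcal A\cup\mathcal B$ that contain edges. This surface uses every edge once and has more than $|\mathcal A|+f-|\mathcal B|$ disks. Tautness gives $|\mathcal B|>|\mathcal A|$.

By Hall's theorem, every edge now belongs to a perfect matching of the faces. Averaging the matchings gives positive lengths to the edges, with sum $1$ around each face. Integrating these lengths maps the cusps to $\mathbb R/\mathbb Z$ so that each face winds once. Break ties arbitrarily.

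In general we induct on the rank. By Lemma 3.2 we may first cut along a maximal invariant family of essential product annuli, pairwise nonparallel in $N$. So we may assume that $N$ is neither a ball nor a product, and that every invariant family of product annuli and product disks is inessential.

Suppose some invariant optimal surface with boundary $\sigma$ has a component that is not parallel to a component of $R$. Decomposing along that surface gives at least two pieces which are not products. All the pieces then have smaller rank, and we are done. So assume there is no such surface.

Take $0\ne y\in H^1(N;\mathbb Z)$. Let $S$ and $S'$ be invariant optimal surfaces bounded by $c+k\sigma$ and $-c+k\sigma$, where $c$ is a coherent system for the double of $y$. We claim that one of the two decompositions lowers the rank.

If not, some Spin$^c$ structure satisfies Juhász's equation for both surfaces. Let $F$ be their double curve sum, glued along $c\cap R$ and pushed off $R$. Adding the two equations gives $\chi(F)=2k\chi(R_+)$. As in Lemma 3.1, $F$ divides into $2k$ invariant optimal surfaces with boundary $\sigma$, and possibly some tori. The former consist of parallel copies of components of $R$, and they cut off a central copy $M_0$ of $M$.

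Inside $M_0$, the surface $S$ consists of pieces of the tori and of traces of the cut and paste. The traces are annuli and disks joining the positive side of one sheet to the negative side of the next. Join them up along the annuli of $S$ in the tori, and discard closed components, which separate. Since the tori also separate, a chain of traces that enters through a torus continues to the positive side, and the result is an invariant family of product annuli and disks. It represents $y$, up to sign and a multiple of $[R_+]$. All its members are inessential, so $y$ is a multiple of the class dual to $R_+$, which is zero because $R_+\subset\partial M$. This contradiction proves the claim, and Lemma 3.2 completes the induction. $\Box$

**Theorem 3.4** *If a hyperbolic knot has an essential tangle decomposition, then $\Pi$ is relatively convex in $\Gamma$.*

**Proof.** Put $A=\pi_1X$ and $Q=\pi_1P$. A Seifert surface for the knot meets $X$ in a surface with one spanning arc on the annulus around each string. Choose such a surface whose double has maximal $\chi$. By the halving argument of Lemma 3.1 it cuts $X$ into taut pieces. Proposition 3.3 and Lemma 2.2 then give an invariant circular order on $A/Q$.

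The universal cover of this circular order is a linearly ordered set with a deck translation $z$. Since $H^2(X;\mathbb Z)=0$, the action of $A$ lifts to it. Each $q\in Q$ moves a lift of the base point by $z^{t(q)}$, where $t:Q\to\mathbb Z$ is the translation number.

The meridians at the two ends of a string are conjugate in $A$, so $t$ takes the same value on them. Also $H_1(X)$ is freely generated by the meridians of the strings. We may therefore change the lift by a homomorphism $A\to\langle z\rangle$ so that $t$ vanishes on all meridians. These generate $Q$, because $P$ is planar. Now the lifted base point has stabilizer exactly $Q$, so $Q$ is relatively convex in $A$.

The same holds for the other tangle. The longitude translates a line in the Bass–Serre tree of $P$, and the meridian fixes that line. By Lemma 2.3, $\Pi$ lies in a proper relatively convex subgroup $H$, which must have infinite index. By Lemma 2.1, $\Pi$ is relatively convex in $H$, and hence in $\Gamma$. $\Box$

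## 4. Surfaces of least energy

From now on $Y$ is as in Theorem 7.1, and $G=\pi_1Y$. Give $Y$ a metric of nonpositive curvature in which the gluing torus $T$ is totally geodesic and the curvature is negative outside a collar of $T$ [Le].

Let $\psi$ be a smooth function on $Y$ equal to $\operatorname{dist}(\cdot,T)^2$ on the collar. For small $a>0$, the level spheres of $\operatorname{dist}(\cdot,x_0)+a\psi$ in $\widetilde Y$ are uniformly mean convex. Indeed, distance spheres are uniformly convex wherever the radial geodesic has recently passed through negative curvature. At the remaining points the tangent plane is transverse to the level tori, and $\psi$ supplies positive mean curvature.

A *domain* is a sublevel set of such a function, or of a $C^2$-small perturbation of it. A compact minimal surface with boundary in a domain lies in that domain.

Fix $\Lambda>0$, to be chosen large in Section 7. The *energy* of a surface is
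$$E(S)=\operatorname{area}(S)-\Lambda\chi(S).$$
A *region* is a closed codimension zero submanifold of $\widetilde Y$, and its energy is that of its frontier. We only use differences of energies, between regions that agree outside a compact set, or outside a set that is compact modulo a group preserving both.

**Definition 4.1** Let $B$ be a domain and $\rho\subset\partial B$ a compact subsurface. Let $F$ minimize $E$ among compact embedded orientable surfaces with boundary $\partial\rho$ and without spheres. The part $Z$ of $B$ bounded by $F\cup\rho$ is a *piece* with *root* $\rho$. A *complete minimizer* is a region whose frontier has no spheres and minimizes $E$ under compactly supported changes that create none. A *minimizer* is a piece or a complete minimizer.

We use two standard facts about minimal surfaces.

(M1) The minimum in Definition 4.1 is attained by a smooth stable minimal surface in $B$. When the boundary curves converge smoothly, a subsequence of these surfaces converges smoothly. The same holds for minimization within a compact mean convex manifold. This follows from minimization in isotopy classes [AS, MSY, Jo], which does not increase $E$, together with compactness for bounded area and genus [Wh].

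(M2) These surfaces have curvature bounded independently of $\Lambda$ away from their boundary [Sch], and the distance between two disjoint nearby sheets satisfies Harnack's inequality. The curvature is also bounded up to the boundary wherever $\partial\rho$ has bounded geometry; compare [DR]. For the last assertion, note that by Lemma 4.2(1) the components in a small ball are least area disks. A blow-up limit is therefore a disk in a half-space, bounded by a line and of quadratic area growth, and it is flat by reflection.

**Lemma 4.2** *(1) Let $S$ be the surface of a minimizer, and let $D$ be an embedded disk of area less than $\Lambda$ with $D\cap S=\partial D$. Then $\partial D$ bounds a disk in $S$ of smaller area.*

*(2) The intersection of the interiors of two minimizers has no bounded component whose closure misses both roots.*

**Proof.** (1) Compressing along $D$ changes $E$ by $2\operatorname{area}(D)-2\Lambda<0$. So it must create a sphere, and $\partial D$ bounds a disk in $S$. If that disk were not smaller, we could replace it by $D$ and round the corner.

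(2) By the usual perturbation [MY] we may take the surfaces transverse. Consider the circles of intersection lying in both domains, and suppose one of them bounds a disk of area less than $\Lambda$ in either surface. A smallest such disk is innermost, and this contradicts (1). Hence every sphere made of pieces of both surfaces has area at least $2\Lambda$, and discarding it does not increase $E$.

Now remove the given component from both minimizers. The sum of the energies is unchanged. Discarding spheres and rounding corners lowers it, a contradiction. $\Box$

**Lemma 4.3** *There is $\eta>0$ such that two sheets of a minimizer, far from its boundary, are at least $\eta$ apart. A sequence of complete minimizers, or of pieces whose domains exhaust $\widetilde Y$, has a subsequence converging smoothly to a complete minimizer.*

**Proof.** By (M2), two adjacent sheets that come very close stay close over disks of area greater than $\Lambda+1$. Replacing the two disks by a thin annulus would lower $E$. The second statement follows from this and the curvature bound. $\Box$

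An open set is *full* if it contains every piece whose root it contains. By Lemma 4.2(2), the interior of a complete minimizer is full. A family of minimizers is *grounded* if its pieces are locally finite and linearly ordered, and each root is covered by the interiors of earlier pieces and of complete members.

**Lemma 4.4** *(1) If a full set $U$ contains the interiors of a grounded family, then some complete minimizer with interior in $U$ contains the whole family. In particular, there is a largest complete minimizer $V(U)$ with interior in $U$.*

*(2) Let $N_0\subset N_1$ be complete minimizers, and let $\rho$ lie between their traces on $\partial B$. Then some piece with root $\rho$ lies between $N_0\cap B$ and $N_1$, and is a limit of pieces with roots in the interior of $\rho$.*

**Proof.** Let $N$ be a complete minimizer. By unique continuation, $N\cap B$ is the only piece with its root. Pieces with slightly smaller roots therefore converge to it, and they lie in $\operatorname{Int}N$. So every compact subset of $\operatorname{Int}N$ is covered by a piece in $\operatorname{Int}N$ whose root is as far away as we like.

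For (1), fix $B$. Take the pieces of the family that meet $B$, together with finitely many of these auxiliary pieces. Choose a root in $U\cap\partial B$ containing their traces in its interior, and let $Z$ be a piece with that root. Apply Lemma 4.2(2) to the closure of $B-Z$ and to each chosen piece in turn. This shows that $Z$ contains their parts in $B$. Now let $B$ grow.

The same comparison proves (2). $\Box$

## 5. Gaps

**Definition 5.1** A *gap* is a component $\Delta$ of $\operatorname{Int}N_1-N_0$, where $N_0\subset N_1$ are complete minimizers. We require that its stabilizer $H\le G$ preserve $N_0$ and $N_1$, and that $\Delta$ be disjoint from its other translates. Its *bottom* lies in $\partial N_0$ and its *top* in $\partial N_1$.

By Lemma 4.4(2), competitors may be taken between $N_0$ and $N_1$, where the components of $\operatorname{Int}N_1-N_0$ contribute independently. So $N_0\cup\overline\Delta$ is a complete minimizer, and we assume that it equals $N_1$. The quotient $\Delta/H$ embeds in $Y$. We write $|\Delta|$ for its volume.

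The frontiers of a closed nested family of complete minimizers form a lamination. By Lemma 4.3, nearby sheets are co-oriented in the same way. By Harnack's inequality the outward unit normal is uniformly Lipschitz.

Extend the normal on $\partial\Delta$ to an $H$-invariant Lipschitz vector field $\xi$. Its zeros stay away from $\partial\Delta$, so they form a compact set modulo $H$. Define
$$J(\Delta)=\int_{\Delta/H}\operatorname{div}\xi-2\Lambda\operatorname{index}(\xi).$$
This does not depend on the extension. If $\overline\Delta/H$ is compact, the divergence theorem and the Poincaré–Hopf theorem give $J(\Delta)=E(\text{top})-E(\text{bottom})$.

An *improvement* of $\Delta$ is an $H$-invariant region between $N_0$ and $N_1$ that differs from $N_0$ in an $H$-cocompact set, has no spheres in its frontier, and has smaller energy than $N_0$.

**Lemma 5.2** *(1) If $\Delta$ is subdivided by a closed $H$-invariant nested family of complete minimizers, then $J(\Delta)$ is the sum of $J$ over the orbits of the new gaps. For a $G$-invariant family in $\widetilde Y$ the sum is $0$, and the sum on one side of a closed separating leaf $S\subset Y$ is $\pm E(S)$.*

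*(2) One can choose $\xi$ so that the part of $\Delta$ of thickness less than $\theta$ contributes $O(\theta|\Delta|)$ to $J(\Delta)$.*

*(3) Push the top slightly into $\Delta$, and taper it down to the bottom far out in the thin part. The resulting regions $N$ differ from $N_0$ cocompactly, and $E(N)-E(N_0)$ tends to $J(\Delta)$. In particular, if $J(\Delta)<0$ then $H$ is nontrivial.*

**Proof.** For (1), use one field for the whole family. It has no zeros on the lamination. Its divergence vanishes almost everywhere on the lamination, since the leaves are minimal and the field has unit length there.

Where $\Delta$ is thin, the top is a graph of height $u$ over the bottom, with derivatives $O(u)$. Use the normals of the intermediate graphs, whose mean curvature is $O(u)$. This gives (2). The area error made in (3) is bounded by a constant times the volume discarded. $\Box$

**Lemma 5.3** *A gap with an improvement contains a gap with the same $N_0$ and with $J<0$.*

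**Proof.** Exhaust $\overline\Delta/H$ by compact manifolds $M_k$, cutting across the thin part along annuli with semicircular cross-section and leaving no compact complementary component. These manifolds are mean convex. In $M_k$, minimize $E$ among sphere-free surfaces that cobound a region with the bottom, and call the result $F_k$.

In the proof of Lemma 4.2(2) we saw that cutting and pasting two minimizing surfaces does not increase their total energy. So the intersection of two minimizing regions in $M_k$ is again minimizing. The same is true in a finite regular cover, where intersecting the deck translates gives an invariant minimizer. Hence the lift of $F_k$ is minimizing in every such cover. Since $H$ is residually finite, the lift to $\overline\Delta$ is minimizing under compactly supported changes within the preimage of $M_k$.

A limit of these lifts bounds an $H$-invariant region $N$ between $N_0$ and $N_1$. It is a complete minimizer by Lemma 4.4(2). In the thin part, a surface separating top from bottom has at least the energy of a single sheet, up to an error bounded by a constant times the volume. So the sum of $J$ over the gaps between $N_0$ and $N$ is at most the limit of the energy differences of the $F_k$. That limit is negative. $\Box$

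## 6. Ladders

To *fill* a region is to add the bounded components of its complement. Let $v$ be an upper bound for the volume enclosed by a closed surface of area $2\Lambda$ in $\widetilde Y$.

**Lemma 6.1** *Let $Z$ be a piece with domain $B$, root $\rho$ and surface $F$. Let $W$ be a filled region with $\rho\subset\operatorname{Int}W$, whose frontier is transverse to $F$ and has no closed component of area less than $2\Lambda$. Assume that*

*(i) every component of $Z\cap W$ meets $\rho$;*

*(ii) every component of $W-\operatorname{Int}B$ meeting $\rho$ is unbounded or has volume greater than $v$.*

*Then the filling $W'$ of $W\cup Z$ satisfies $E(W')\le E(W)$.*

**Proof.** We induct on the number of circles of $F\cap\partial W$.

Suppose first that none of them bounds a disk of area less than $\Lambda$ in either surface. By (i), and since $W$ is filled, the surface of $Z\cap W$ has no closed component. So its energy is at least $E(F)$, and by cut and paste $E(W\cup Z)\le E(W)$. Every sphere in the frontier of $W\cup Z$ has area at least $2\Lambda$, so filling does not increase the energy.

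Otherwise let $D$ be a smallest such disk. It is innermost, and by Lemma 4.2(1) it lies in $F$. Surger $\partial W$ along $D$, discard any closed component of area less than $2\Lambda$, and fill. Call the result $W_1$. Then $d=E(W)-E(W_1)\ge0$: compression lowers the energy, and if a small sphere is discarded then $D$ has replaced a disk of no smaller area.

If $D$ lies outside $W$, then everything added lies in $W'$, up to a small push. So $W_1$ satisfies the hypotheses and has the same filled union with $Z$, and induction applies.

If $D$ lies inside $W$, a discarded part of $W$ misses $\rho$ by (ii), and hence misses $Z$ by (i). So $W_1$ satisfies the hypotheses, and $W\cup Z$ undergoes the same surgery as $W$. After filling, its energy has dropped by $d$ or by $0$, according as the adjacent complementary component is unbounded or bounded. Thus
$$E(W')\le E(W_1')+d\le E(W_1)+d=E(W).\qquad\Box$$

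Let $H$ be left-ordered, let $W_0$ be an $H$-invariant filled region, and let $Z_1,\dots,Z_m$ be compact regions. Add the translates $gZ_i$ to $W_0$ in the lexicographic order on $(g,i)$, filling at every stage. Let $W_\infty$ be the result, and let $\delta_i$ be the change in energy when $Z_i$ is added. Then, modulo $H$,
$$E(W_\infty)-E(W_0)=\delta_1+\dots+\delta_m.\tag{$*$}$$

To see this, note that a bounded complementary component is created when its last face is added. So it is a translate of one of finitely many sets, and filling is a local operation. Area and Euler characteristic are then sums of local terms over the cells of the arrangement. The change at a cell $x$ caused by $gZ_i$ equals the change at $g^{-1}x$ caused by $Z_i$, and summing gives $(*)$.

When the $Z_i$ are pieces, we obtain general position by pushing their surfaces slightly inward. Lemma 6.1 then holds in a nearby metric, so the resulting errors in the $\delta_i$ are as small as we like.

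**Definition 6.2** Let $(H,N_0,N_1)$ come from a gap, or be $(G,\emptyset,\widetilde Y)$. Fix a left order on $H$, and an open set $O$ with compact closure in $\operatorname{Int}N_1$. A *ladder with seed $O$* is a finite sequence of pieces $Z_i\subset\operatorname{Int}N_1$ such that the root of each $Z_i$ lies in
$$\operatorname{Int}N_0\ \cup\ \bigcup_{g\le1}gO\ \cup\bigcup_{(g,j)<(1,i)}g\operatorname{Int}Z_j .$$
A *free ladder* is one with empty seed that is not contained in $N_0$.

**Lemma 6.3** *For $(G,\emptyset,\widetilde Y)$, the translates of a free ladder do not cover $\widetilde Y$.*

**Proof.** Apply $(*)$ with $W_0=\emptyset$. We check the hypotheses of Lemma 6.1 when $Z_i$ is added to $W$.

Suppose a component of $Z_i\cap W$ misses the root of $Z_i$. The earliest piece meeting this component has its own root outside the component. This contradicts Lemma 4.2(2), so (i) holds. The same argument with the maximum principle shows that $W-\operatorname{Int}B$ has no bounded component. Hence every $\delta_i\le0$.

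Some stage of $W$ has a transverse corner, since nested complete minimal frontiers cannot differ in a compact set. If the translates cover $\widetilde Y$, a part of this corner is swallowed at a later step. Round it just before that step. This lowers $E(W)$ by a definite amount, and it changes neither the hypotheses of Lemma 6.1 nor the filled union. So some $\delta_i<0$, whereas the left side of $(*)$ is zero. $\Box$

Given a seed $O$, let $U$ be the union of $\operatorname{Int}N_0$, the sets $gO$, and the sets $g\operatorname{Int}Z_j$, over all $g\le1$ and all ladders with seed $O$. Ladders can be concatenated and extended, so $U$ is full. Put $V_h=hV(U)$ for $h\in H$. This is an increasing $H$-invariant family of complete minimizers between $N_0$ and $N_1$. We add its monotone limits, including $V_{-\infty}$ and $V_{+\infty}$.

**Lemma 6.4** *(1) Let $t$ be a nonempty initial segment of $H$, and let $N_0'$ be the limit of the $V_h$ for $h\in t$. Let $\Delta'\subset N_1$ be a gap over $N_0'$ whose stabilizer $H'$ is nontrivial and preserves $t$. Then for some left order on $H'$, the gap $\Delta'$ has no free ladder.*

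*(2) If $V_{-\infty}=N_1$ and $O\not\subset N_0$, then there is a free ladder whose translates cover $O-N_0$.*

*(3) For a gap with $J<0$, the seed can be chosen so that $V_1\ne N_0$. The same is true for $(G,\emptyset,\widetilde Y)$, with a seed whose translates cover $\widetilde Y$.*

**Proof.** (1) Each $h\in t$ orders $H'$ by comparing the points $gh$. Take a limit of these orders as $h$ increases in $t$, and suppose it admits a free ladder.

The ladder conditions involve finitely many elements of $H'$ and a compact subset of $\operatorname{Int}N_0'$. So for some $h\in t$, the translates of the ladder by the elements $g$ with $gh\le h$ form a grounded family together with $V_h$. After translation by $h^{-1}$, its pieces can be appended to a ladder with seed $O$. Hence the family lies in $hU$. By Lemma 4.4(1) it lies in $V_h\subset N_0'$, a contradiction.

(2) We have $\overline O\subset hU$ for every $h$. Take $h<1$ so small that $gO$ misses $\overline O$ for all $g\le h$. By compactness, $\overline O$ is covered by $\operatorname{Int}N_0$ and the translates, with $g\le h$, of a single ladder. Every copy of the seed used by that ladder is then covered by earlier pieces. So the ladder is free.

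(3) Consider first $(G,\emptyset,\widetilde Y)$. Let $K\subset O$ be a compact set whose translates cover $\widetilde Y$. In a large domain $B$, take a piece $Z$ whose root lies in $U$ and contains a neighborhood of $\partial B\cap\bigcup_{g\le1}gK$. If $V_1=\emptyset$, then $Z$ misses $K$ when $B$ is large. The closure of $B-Z$ is then a free ladder for the reversed order, and its translates cover $\widetilde Y$. This contradicts Lemma 6.3.

Now let $J(\Delta)<0$. We follow the same plan, with extra care near the top and bottom. Fix a radius $R$ that is large in terms of $\Lambda$.

*The seed.* For small $\epsilon$, Lemma 5.2(3) gives $N$ with $E(N)-E(N_0)<J(\Delta)/2$. We arrange that $\Delta-N$, and a neighborhood of the taper, lie within $\epsilon/2$ of the top. Let $W_0$ be a very small neighborhood of the complement of $N$.

Choose a compact set $K$ with $HK\supset N-N_0$. Choose a smooth region $D$ with $N_0\subset D\subset N$, containing $N\cap gK$ for all $g\le1$, such that $D-N_0$ stays within a bounded distance of these sets. Using a cutoff function, arrange that near the top $D$ is the region beneath a graph, with derivative bounds independent of $\epsilon$. Choose $O$ so that $D-N_0\subset\bigcup_{g\le1}gO$.

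Let $B$ be a large domain. Perturb its boundary to be transverse to the top, with an angle bounded below independently of $B$ and $\epsilon$. This can be done by Sard's theorem on boundedly many families of disjoint patches, since both surfaces have bounded geometry. Let $Z$ be the piece with root $D\cap\partial B$ given by Lemma 4.4(2). Its interior lies in $U$. Let $F$ be its surface, and let $Z^*$ be the complementary piece.

*Claim. If $\epsilon$ is small, there is no point within $\epsilon$ of the top at which $F$ is nearly parallel to the top with $Z^*$ beneath it.*

Otherwise let $\epsilon\to0$. By (M2) the sheets through such points converge, up to the boundary. By the maximum principle the limit lies in the top. These sheets cannot reach $\partial F$, since by transversality a nearly parallel sheet ending on $\partial F$ has $Z$ beneath it. So they extend over large disks, with a thin layer of $Z$ above them. This contradicts Lemma 4.3 and proves the claim.

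*The sweep.* Suppose $V_1=N_0$. Then $Z$ converges to $N_0$ as $B$ grows. Given $\delta>0$, we may therefore assume that $Z^*$ contains every point within $2R$ of $K$ that is at least $\delta$ from $N_0$. Let $s$ be the slab of points within $2\delta$ of the bottom, over the $R$-neighborhood of $K$. Add the translates $gZ^*$ and $gs$ to $W_0$, in decreasing order of $g$, with $s$ following $Z^*$.

We check the hypotheses of Lemma 6.1 when $Z^*$ is added to $W$. A point of its root lies either in $\operatorname{Int}W_0$ or in some $gK$ with $g>1$. In the second case $W$ contains the part of its $R$-neighborhood outside $N_0$. From a root point we can move away from $B$, first radially and then along $\partial N_0$ or $\partial N_1$, by uniform mean convexity. With Lemma 4.3, this gives (ii).

For (i), suppose that a component $C$ of $Z^*\cap W$ misses the root.

* $C$ misses $W_0$. Indeed, it misses $B-N_1$, whose components all reach the root. So a point of $C\cap W_0$ nearest the top would contradict the claim.
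* The earliest added set meeting $C$ is not a translate of $Z^*$. This follows from Lemma 4.2(2), as in Lemma 6.3.
* If $C$ meets $gs$, then it meets the earlier set $gZ^*$. Otherwise a sheet of $F$ passes within $2\delta$ of the bottom with $Z^*$ beneath it. By Harnack's inequality and Lemma 4.3, this sheet runs close to the bottom until it comes near $\partial F$. If that happens in $W_0$, the claim is contradicted. If it happens elsewhere, then $W$ contains everything nearby outside $N_0$, and $C$ reaches the root.

These three statements are incompatible, so (i) holds. Thus adding $Z^*$ does not increase the energy.

For the same reasons, the frontier of $W$ inside $s$ consists of graphs over the bottom and of sides of earlier slabs. So adding $s$ is an isotopy, and it changes the area by $O(\delta)$.

Finally, the frontier of $W_\infty$ is a graph arbitrarily close to $\partial N_0$. So $(*)$ gives $E(N_0)\le E(N)$, up to an arbitrarily small error. This contradicts the choice of $N$. $\Box$

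**Proposition 6.5** *A gap with $J<0$ has a free ladder for every left order on its stabilizer.*

**Proof.** Suppose not. Fix $c>0$ such that some counterexample satisfies $J(\Delta)\le-c|\Delta|$, and call such counterexamples *bad*. By Lemma 5.2(2) their volumes are bounded below. Order gaps by inclusion of the intervals $[N_0,N_1]$.

We first find a minimal bad gap. Take a decreasing sequence of bad gaps $\Delta_n$, such that $|\Delta_{n+1}|$ is within $1/n$ of the infimum over bad gaps in $\Delta_n$. Their thick parts converge in $Y$. By Lemma 5.2(2), $J(\Delta_n)$ tends to the sum of $J$ over the limiting gaps. So one of these, $\Delta_\infty$, satisfies $J\le-c|\Delta_\infty|$.

After translating, $\Delta_\infty$ lies in every $\Delta_n$. Order its stabilizer by a limit of the restrictions of the bad orders. A free ladder for this order would be one for $\Delta_n$, for some large $n$. Hence $\Delta_\infty$ is bad, and by construction it is minimal.

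Let $\Delta$ be a minimal bad gap, with its order, and form the family $V_h$ using the seed of Lemma 6.4(3). By Lemma 5.2(1), some gap $\Delta'$ of this subdivision has $J(\Delta')\le-c|\Delta'|$.

Suppose $\Delta'\subset V_{-\infty}$. If $\Delta'=\Delta$, then Lemma 6.4(2) gives a free ladder. If not, then by minimality $\Delta'$ has a free ladder for the restricted order. It is also a free ladder for $\Delta$, since the two gaps have the same $N_0$. Both conclusions are impossible.

So Lemma 6.4(1) applies, and $\Delta'$ is bad. Hence $\Delta'=\Delta$. Then $V_h=N_0$ for some $h$, and so for all $h$. This contradicts Lemma 6.4(3). $\Box$

## 7. Taut foliations and L-space surgery

**Theorem 7.1** *Let $Y$ be a rational homology sphere obtained by gluing two hyperbolic knot exteriors. If $\pi_1Y$ is left-orderable, then $Y$ has a co-oriented taut foliation.*

**Proof.** Form the family $V_h$ for $(G,\emptyset,\widetilde Y)$, with the seed of Lemma 6.4(3). Then $V_1\neq\emptyset$. Also $V_{-\infty}\ne\widetilde Y$, by Lemmas 6.4(2) and 6.3. So the frontiers project to a nonempty co-oriented lamination $\mathcal L$ of $Y$.

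By Lemma 5.3, Lemma 6.4(1) and Proposition 6.5, no gap outside $V_{-\infty}$ has an improvement. In particular these gaps have $J\ge0$. If $V_{-\infty}$ were nonempty, it would contribute the positive energy of its frontier to the total, which is zero by Lemma 5.2(1). Hence $V_{-\infty}=\emptyset$, every gap has $J=0$, and $\mathcal L$ has no closed leaf. Since $J=0$, the energy of the top of a gap cannot be lowered inside the gap either.

We now choose $\Lambda$. The curvature of $\mathcal L$ is bounded independently of $\Lambda$, and $Y$ has finite volume. So the complement of $\mathcal L$ is the union of a bounded number of cells of bounded geometry and of $I$-bundles with short fibers. The vertical boundary of these bundles has bounded length. All bounds in the rest of the proof are independent of $\Lambda$.

An $I$-bundle over a disk has bounded area, by the isoperimetric inequality for minimal disks. Now consider a bundle whose two sides both belong to the bottom, or both to the top. It is compact, by the argument of Lemma 4.3. Replacing its horizontal boundary by its vertical boundary must not lower the energy. Unless the base is a disk, this replacement does not increase $-\chi$, so again the area is bounded.

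Add the bundles of these two kinds to the cells. We obtain a sutured manifold $M$, with $R_+$ in the tops and $R_-$ in the bottoms, made of a bounded number of cells. It is irreducible, since $\mathcal L$ has no leaf in a ball.

Only finitely many cell structures occur. For each one that is not taut, fix a compression of $R_\pm$, or a surface of smaller norm with the same boundary. This gives a competitor with larger Euler characteristic and bounded area. When $\Lambda$ is large, it has smaller energy, which is impossible. So for large $\Lambda$ the manifold $M$ is taut. It remains taut when we add the remaining compact product bundles, which are attached along incompressible product annuli [Ga, Lemma 3.12].

By [Ga, Theorems 4.2 and 5.1], $M$ has a co-oriented foliation tangent to $R_\pm$ and transverse to the sutures. It is built from a hierarchy of surfaces with boundary, so it has no closed leaf. What is left of $Y$ consists of products over noncompact surfaces, and any boundary holonomy extends over such a product. We obtain a co-oriented foliation of $Y$ without compact leaves, which is therefore taut. $\Box$

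**Theorem 7.2** *A hyperbolic knot in $S^3$ with an essential tangle decomposition has no nontrivial L-space surgery.*

**Proof.** Suppose $K$ has one. After mirroring, its L-space slopes form the interval $[2g(K)-1,\infty]$ [OS3]. Glue two copies of the exterior by a map that takes the complement of the open interval $(2g(K)-1,\infty)$ into that open interval. Such a map is obtained by composing any gluing map with a high power of a suitable hyperbolic matrix.

Every slope is then an interior L-space slope for at least one side. By the gluing theorem of Hanselman, Rasmussen and Watson [HRW], the resulting manifold $Y$ is an L-space.

By Theorem 3.4 and Lemma 2.3(1), $\Pi$ is relatively convex in $\pi_1Y=\Gamma*_\Pi\Gamma$. Since $\Pi$ is left-orderable, so is $\pi_1Y$. By Theorem 7.1, $Y$ has a co-oriented taut foliation. This is impossible for an L-space [OS1, Bo, KR]. $\Box$

**Corollary 7.3** *Let $K$ be a hyperbolic knot with a nontrivial surgery that has finite fundamental group, or is any other L-space. Then its exterior contains no essential meridional planar surface, and every thin position of $K$ is a bridge position.*

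**Proof.** The first assertion is Theorem 7.2. Thompson [Th] showed that it implies the second. $\Box$

## References

[ADS] Y. Antolín, W. Dicks and Z. Šunić, *Left relatively convex subgroups*, in Topological Methods in Group Theory, Cambridge, 2018.

[AS] F. Almgren and L. Simon, *Existence of embedded solutions of Plateau's problem*, Ann. Scuola Norm. Sup. Pisa 6 (1979).

[Ba] V. Bangert, *On minimal laminations of the torus*, Ann. Inst. H. Poincaré Anal. Non Linéaire 6 (1989).

[BC] S. Boyer and A. Clay, *Foliations, orders, representations, L-spaces and graph manifolds*, Adv. Math. 310 (2017).

[BG] V. Bludov and A. Glass, *Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup*, Proc. London Math. Soc. 99 (2009).

[BGH] S. Boyer, C. Gordon and Y. Hu, *Slope detection and toroidal 3-manifolds*, arXiv:2106.14378.

[BGW] S. Boyer, C. Gordon and L. Watson, *On L-spaces and left-orderable fundamental groups*, Math. Ann. 356 (2013).

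[BHW] H. Baik, S. Hensel and C. Wu, *Left orderability, foliations, and transverse $(\pi_1,\mathbb R)$ structures for 3-manifolds with sphere boundary*, preprint.

[BM] K. Baker and A. Moore, *Montesinos knots, Hopf plumbings, and L-space surgeries*, J. Math. Soc. Japan 70 (2018).

[Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).

[CD] D. Calegari and N. Dunfield, *Laminations and groups of homeomorphisms of the circle*, Invent. Math. 152 (2003).

[DR] C. De Lellis and J. Ramic, *Min-max theory for minimal hypersurfaces with boundary*, Ann. Inst. Fourier 68 (2018).

[DS] W. Dicks and Z. Šunić, *Orders on trees and free products of left-ordered groups*, Canad. Math. Bull. 63 (2020).

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[HRW] J. Hanselman, J. Rasmussen and L. Watson, *Bordered Floer homology for manifolds with torus boundary via immersed curves*, J. Amer. Math. Soc. 37 (2024).

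[Jo] J. Jost, *Existence results for embedded minimal surfaces of controlled topological type, II*, Ann. Scuola Norm. Sup. Pisa 13 (1986).

[JS] W. Jaco and P. Shalen, *Seifert fibered spaces in 3-manifolds*, Mem. Amer. Math. Soc. 220 (1979).

[Ju1] A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).

[Ju2] A. Juhász, *The sutured Floer homology polytope*, Geom. Topol. 14 (2010).

[KR] W. Kazez and R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).

[Kr] D. Krcatovich, *The reduced knot Floer complex*, Topology Appl. 194 (2015).

[La] M. Lackenby, *Taut ideal triangulations of 3-manifolds*, Geom. Topol. 4 (2000).

[Le] B. Leeb, *3-manifolds with(out) metrics of nonpositive curvature*, Invent. Math. 122 (1995).

[Li] T. Li, *Taut foliations of 3-manifolds with Heegaard genus two*, Duke Math. J. 173 (2024).

[LM] T. Lidman and A. Moore, *Pretzel knots with L-space surgeries*, Michigan Math. J. 65 (2016).

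[LMZ] T. Lidman, A. Moore and C. Zibrowius, *L-space knots have no essential Conway spheres*, Geom. Topol. 26 (2022).

[MSY] W. Meeks, L. Simon and S.-T. Yau, *Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature*, Ann. of Math. 116 (1982).

[MY] W. Meeks and S.-T. Yau, *The classical Plateau problem and the topology of three-dimensional manifolds*, Topology 21 (1982).

[Ni] Y. Ni, *Knot Floer homology detects fibred knots*, Invent. Math. 170 (2007).

[OS1] P. Ozsváth and Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).

[OS2] P. Ozsváth and Z. Szabó, *On knot Floer homology and lens space surgeries*, Topology 44 (2005).

[OS3] P. Ozsváth and Z. Szabó, *Knot Floer homology and rational surgeries*, Algebr. Geom. Topol. 11 (2011).

[Sc] M. Scharlemann, *Sutured manifolds and generalized Thurston norms*, J. Differential Geom. 29 (1989).

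[Sch] R. Schoen, *Estimates for stable minimal surfaces in three-dimensional manifolds*, Ann. of Math. Stud. 103 (1983).

[Th] A. Thompson, *Thin position and bridge number for knots in the 3-sphere*, Topology 36 (1997).

[Wh] B. White, *Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals*, Invent. Math. 88 (1987).

[Wu] Y.-Q. Wu, *Persistently laminar branched surfaces*, arXiv:1008.2680.
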